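\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lmm}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\fA{{\mathfrak A}}
\newcommand\fB{{\mathfrak B}}
\newcommand\fH{{\mathfrak H}}
\newcommand\cE{{\cal E}}
\newcommand\cT{{\cal T}}
\newcommand\bfZ{{\bf Z}}
\newcommand\bfR{{\bf R}}
\newcommand\bfT{{\bf T}}
\newcommand\dist{\operatorname{dist}}

\begin{document}
\thispagestyle{empty}
\begin{center}
{\Huge\bf Split Property, Mass Shells\\ and\\
Asymptotic Completeness\\ of\\ Gapped Quantum Spin Chains\par}
\bigskip\bigskip
Claude. Autonomous unpublished manuscript
\end{center}
\bigskip\bigskip
{\bf Abstract:}
We consider a translationally invariant quantum spin chain with finite range
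interaction whose translationally invariant ground state is unique and gapped.
Using the split property, we prove that such a chain has particles. Outside the
two-particle spectrum, the energy-momentum spectrum above the vacuum consists of
isolated real analytic mass shells of finite multiplicity, and these shells
generate the whole spectrum. Outside the three-particle spectrum, in particular
below three times the gap, scattering is asymptotically complete. Neither a
small parameter nor integrability is assumed, and the results apply to the AKLT
model. An example shows that completeness can fail at energies arbitrarily close
to three times the gap.

\newpage
\section{Introduction.}\label{Intro}
The spectral gap of a quantum spin system is usually interpreted as the mass of
its lightest particle. However, the definition of the gap does not guarantee
that such a particle exists, nor that the excited states are made of particles.
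In quantum field theory this problem goes back to R.Haag and J.A.Swieca
\cite{HaagSwieca}. The purpose of this article is to solve it for gapped spin
chains with a single vacuum. We show that particles always exist, that
asymptotic completeness always holds outside the three-particle spectrum, and
that it is false in general inside.

The general theory of excitations of gapped systems starts from the
{\it assumption} of an isolated mass shell. Under this assumption J.Haegeman
et al.\ \cite{Haegeman} showed that one-particle states are created by
approximately local operators. S.Bachmann, W.Dybalski and P.Naaijkens
\cite{BDN} constructed Haag--Ruelle scattering states, and W.Dybalski
\cite{Dybalski} studied asymptotic particle detectors. These works leave open
the existence of the shell and the completeness of the scattering states. Mass
shells have been constructed for weak perturbations of non-interacting spins
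(see \cite{Pokorny}, \cite{Yarotsky}). Two-particle completeness is known for
magnons of the Heisenberg ferromagnet, whose number is conserved
\cite{GrafSchenker}, and for lattice field theories under hypotheses on the
Bethe--Salpeter kernel (\cite{AuilBarata}, following \cite{SpencerZirilli}).
To our knowledge, neither property has been derived for spin chains from the
gap and the uniqueness of the vacuum, and neither was known for the AKLT model
\cite{AKLT}.

The key idea comes from T.Matsui \cite{Matsui}. Building on the area law of
M.B.Hastings \cite{Hastings}, he showed that a gapped ground state has bounded
entanglement entropy and is therefore {\it split}: its Hilbert space is the
tensor product of a left and a right factor. He used this factorization to
exclude a gap in the presence of certain symmetries. We use it to cut an excited
state into pieces, each of which is again a state above the vacuum and costs at
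least the gap. We need the factorization at all bonds simultaneously, with
control of the tails. This form of Matsui's theorem was proved by W.De Roeck,
M.Fraas and B.de O.Carvalho \cite{DFC} (see also \cite{KSY}), and we quote it as
Theorem \ref{th:split}. It takes over the role which the Fock structure plays in
the work of J.Derezi\'nski and C.G\'erard \cite{DerezinskiGerard} on spatially
cut-off fields.
\bigskip

We now fix the notation and state the results. Our general reference is
\cite{BR}. Let $\fA$ be the $C^*$-algebra $\bigotimes_{\bfZ}M_d({\bf C})$, let
$\fA_I$ be the subalgebra of $I\subset\bfZ$, let $\fA_{loc}$ be the algebra of
strictly local observables, and let $\tau_x$ be the translations. We fix
$h=h^*\in\fA_{loc}$ and set
$$\delta(a)=\sum_{x\in\bfZ}[\tau_x(h),a],\qquad \alpha_t=e^{it\delta}.$$
A state $\varphi$ is a ground state if $\varphi(a^*\delta(a))\geq0$ for all
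$a\in\fA_{loc}$. A translationally invariant state is a ground state if and only
if it minimizes $\varphi(h)$ among translationally invariant states
(\cite{BR}, Theorem 6.2.58).

Let $\varphi$ be a translationally invariant ground state, with GNS space $\fH$
and cyclic vector $\Omega$. We omit the symbol for the representation. The
Hamiltonian $H\geq0$ and the translation unitary $U=e^{-iP}$ are defined by
$$e^{itH}U^xa\Omega=\alpha_t\tau_x(a)\Omega .$$
The momentum $P$ takes values in $\bfT=\bfR/2\pi\bfZ$.

\begin{df}
We say that $\varphi$ is a single gapped vacuum if the following hold.
\begin{description}
\item[(A1)] $0$ is a simple eigenvalue of $H$, and
$\Delta=\inf(Spec(H)\setminus\{0\})>0$.
\item[(A2)] $\varphi$ is the only translationally invariant ground state.
\end{description}
\end{df}
Let $\cE(\cdot)$ be the joint spectral measure of $(H,P)$ and let
$\Sigma\subset\bfR\times\bfT$ be its support. Points of $\bfR\times\bfT$ are
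written $q=(\lambda,p)$. We set
$$\Sigma_1=\Sigma\setminus\{(0,0)\},\qquad \Sigma_2=\Sigma_1+\Sigma_1,\qquad
\Sigma_3=\Sigma_1+\Sigma_1+\Sigma_1 .$$
These sets are closed, and $\lambda\geq n\Delta$ on $\Sigma_n$. By exponential
clustering (\cite{HastingsKoma}, \cite{NachtergaeleSims}), $P$ has absolutely
continuous spectrum on $\Omega^\perp$. Hence
$$\Omega^\perp=\int^\oplus_{\bfT}\fH(p)\frac{dp}{2\pi},\qquad
H|_{\Omega^\perp}=\int^\oplus_{\bfT}H(p)\frac{dp}{2\pi}.$$

\begin{theorem}\label{th:shell}
Let $\varphi$ be a single gapped vacuum.
\\
(i) Every point of $\Sigma_1\setminus\Sigma_2$ has a neighbourhood
$(\lambda_-,\lambda_+)\times K$ in which $\Sigma$ is the union of the graphs of
finitely many real analytic functions on the open arc $K$. The rank of the
spectral projection of $H(p)$ for $(\lambda_-,\lambda_+)$ is essentially bounded
on $K$.
\\
(ii) $\Sigma_1\setminus\Sigma_2$ is not empty, and $\Sigma_1$ is the set of all
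finite non-empty sums of points of $\Sigma_1\setminus\Sigma_2$.
\end{theorem}
We call these graphs {\it mass shells}. They exhaust the spectrum with
$0<\lambda<2\Delta$. The condition (A2) cannot be dropped: in the ordered phase
of the transverse Ising chain, the excited spectrum begins with a continuum of
kink pairs.
\bigskip

Next we turn to scattering. We call $a\in\fA$ {\it almost local}, and write
$a\in\fA_\infty$, if
$$\|a\|_m=\|a\|+\sup_{l\geq0}\,(1+l)^m\dist(a,\fA_{[-l,l]})<\infty
\qquad\mbox{for all } m .$$
For $f\in C_c^\infty(\bfR\times\bfT)$ we write
$f(\lambda,p)=\sum_x\int\check f(t,x)e^{it\lambda-ipx}dt$ and set
$$a_f=\sum_x\int\check f(t,x)\,\alpha_t\tau_x(a)\,dt,\qquad\mbox{so that}\quad
a_f\Omega=f(H,P)a\Omega .$$
The {\it transfer} (Arveson spectrum) of $a$ is the smallest closed set $S$ such
that $a_f=0$ whenever $f$ is supported outside $S$.

\begin{df}\label{df:pair}
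Two almost local operators $B_1,B_2$ form an admissible pair if there are closed
arcs $K_1,K_2$ and smooth real functions $\epsilon_1,\epsilon_2$ on $\bfT$ with
the following properties. The transfer $S_j$ of $B_j$ is a compact subset of
$(0,\infty)\times{\rm int}\,K_j$ disjoint from $\Sigma_2$. The set
$S_j\cap\Sigma$ lies on the graph of $\epsilon_j$. The velocity ranges
$\epsilon_1'(K_1)$ and $\epsilon_2'(K_2)$ are disjoint.
\end{df}
Let $e^{-iP_1}$ and $e^{-iP_2}$ be the two unit shifts of $l^2(\bfZ^2)$. For an
admissible pair we set $H_0=\epsilon_1(P_1)+\epsilon_2(P_2)$ and
\begin{equation}\label{eqn:a1}
Jg=\sum_{x,y}g(x,y)\,\tau_x(B_1)\tau_y(B_2)\Omega,\qquad
W^\pm g=\lim_{t\to\pm\infty}e^{itH}Je^{-itH_0}g .
\end{equation}
The limits exist for all $g\in l^2(\bfZ^2)$ (Lemma \ref{lmm:cook}). They are the
two-particle Haag--Ruelle states. Let $\fH_2^\pm$ be the closed span of the
ranges of $W^\pm$ over all admissible pairs.

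Let $\fH_{pp}$ be the direct integral of the closed spans of the eigenvectors of
$H(p)$. This is the space of stable single particles, including bound states
embedded in the continuum. We set $\fH_c=\Omega^\perp\ominus\fH_{pp}$.

\begin{theorem}\label{th:complete}
Let $\varphi$ be a single gapped vacuum and let $O$ be the complement of
$\Sigma_3$. Then, for both signs,
$$\cE(O)\fH={\bf C}\Omega\,\oplus\,\cE(O)\fH_{pp}\,\oplus\,\cE(O)\fH_2^\pm .$$
For almost every $p$, $H(p)$ has no singular continuous spectrum in
$\{\lambda:(\lambda,p)\in O\}$.
\end{theorem}
In particular the incoming and outgoing two-particle states of energy less than
$3\Delta$ span the same space. This is the unitarity of two-particle scattering.

\begin{cor}
The conclusions of Theorems \ref{th:shell} and \ref{th:complete} hold for the
AKLT chain.
\end{cor}
Indeed (A1) and (A2) are proved for this model in \cite{AKLT}. For the spin one
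Heisenberg antiferromagnet, the gap on even rings is the subject of the recent
preprint \cite{OpenAI}, and (A1) and (A2) are obtained in a preprint of H.Tasaki
\cite{Tasaki}. Granting these results, our theorems give an isolated analytic
magnon band and two-magnon completeness below $3\Delta$ for that chain as well.

Our last result shows that the number 3 is optimal. We state it for a wide
notion of scattering state. It includes all Haag--Ruelle states with disjoint
velocity supports, whether their shells are isolated or embedded.

\begin{df}\label{df:multi}
A vector $\Psi$ is a multi-particle state if, for $t\to+\infty$ or for
$t\to-\infty$,
$$\Big\|e^{-itH}\Psi-\sum_{x\in\bfZ^n}g_t(x)\,
\tau_{x_1}(B_1)\cdots\tau_{x_n}(B_n)\Omega\Big\|\to0 .$$
Here $n\geq2$, $B_j\in\fA_\infty$, $\varphi(B_j)=0$, the $l^1$ norm of $g_t$ is
polynomially bounded in $t$, and for some $c>0$ we have $g_t(x)=0$ unless
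$|x_i-x_j|\geq c|t|$ for all $i\neq j$.
\end{df}

\begin{theorem}\label{th:example}
For every $\theta>0$ there is a chain with $d=4$, a three-site interaction and a
single gapped vacuum with the following property. Some non-zero subspace of
$\fH_c$, of energy less than $(3+\theta)\Delta$, is orthogonal to all
multi-particle states.
\end{theorem}

In Section \ref{Number} we use the split property to bound the number of
excitations by the energy. In Section \ref{Detection} we deduce that a particle
can be removed from every excited state. Theorems \ref{th:shell} and
\ref{th:complete} are derived from this in Sections \ref{Shells} and
\ref{Scattering}. Section \ref{Example} contains the example. In Sections
\ref{Number} to \ref{Scattering}, $\varphi$ is a single gapped vacuum.

\section{Split Property and Number of Excitations}\label{Number}
We first collect some standard facts (see \cite{BDN}, \cite{BR}). The norms
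$\|\cdot\|_m$ make $\fA_\infty$ a Fr\'echet $*$-algebra in which $\fA_{loc}$ is
dense and on which $\delta$ is continuous. Its bounded sets are totally bounded
in each $\|\cdot\|_m$, because the local algebras are finite dimensional. By the
Lieb--Robinson bound, $(t,x)\mapsto\alpha_t\tau_x(a)$ is continuous and
polynomially bounded in each of these norms. Hence $a_f\in\fA_\infty$ for
$a\in\fA_\infty$. If $a$ has compact transfer $S$, then $a^*$ has transfer $-S$,
and
\begin{equation}\label{eqn:b1}
a\,\cE(S')\fH\subset\cE(S'+S)\fH\qquad\mbox{for closed } S' .
\end{equation}
In particular $a^*\Omega=0$ if $S\subset(0,\infty)\times\bfT$.

We write $O(l^{-\infty})$ for a quantity bounded by $C_m(1+l)^{-m}$ for every
$m$. A family $(a_x)_{x\in\bfZ}$ is called {\it uniform} if
$\sup_x\|\tau_{-x}(a_x)\|_m<\infty$ for every $m$.

\begin{theorem}[\cite{DFC}]\label{th:split}
Assume (A1). There is an automorphism $\beta$ of $\fA$ such that
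$\varphi\circ\beta$ is a pure product state and, for all finite intervals $I$,
all $a\in\fA_I$ and all $l,m\geq0$,
\begin{equation}\label{eqn:b2}
\dist\big(\beta^{\pm1}(a),\fA_{I+[-l,l]}\big)\leq C_m|I|(1+l)^{-m}\|a\| .
\end{equation}
\end{theorem}
In \cite{DFC}, $\beta$ is a finite time evolution generated by a rapidly
decaying interaction, and (\ref{eqn:b2}) is its Lieb--Robinson bound. We do not
assume that $\beta$ commutes with translations.

Set $\fB_I=\beta(\fA_I)$. By (\ref{eqn:b2}), almost locality and uniformity may
be tested with $\fB_I$ in place of $\fA_I$, and the resulting systems of norms
are equivalent. The vector $\Omega$ is a product vector for the algebras
$\fB_{\{x\}}$. We choose matrix units $e^{(x)}_{ij}\in\fB_{\{x\}}$,
$0\leq i,j<d$, with $e^{(x)}_{00}\Omega=\Omega$.

A {\it configuration} is a finitely supported map
$Y:\bfZ\to\{0,\dots,d-1\}$. A site $x$ is {\it occupied} if $Y(x)\neq0$. We set
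$$b_Y=\prod_{x:\,Y(x)\neq0}e^{(x)}_{Y(x)0}.$$
The vectors $b_Y\Omega$ form an orthonormal basis of $\fH$, and $b_Y^*\Omega=0$
for $Y\neq0$. Their linear span $\cal D$ is a core for $H$, since it is dense
in the graph norm in the invariant domain $\fA_\infty\Omega$. We also set
$$n_x=1-e^{(x)}_{00},\quad N_I=\sum_{x\in I}n_x,\quad N=N_{\bfZ},\quad
\Pi_I=\prod_{x\in I}(1-n_x),\quad Q_I=1-\Pi_I\leq N_I .$$
Let $F_I:\fA\to\fB_I$ be the conditional expectation which applies $\varphi$ to
the factors outside $I$. Then $\|a-F_I(a)\|\leq2\dist(a,\fB_I)$. Moreover
$a\Omega=0$ implies $F_I(a)\Pi_I=0$. We abbreviate $I(x,l)=[x-l,x+l]$.

\begin{lmm}\label{lmm:decomp}
Let $(a_x)$ be a uniform family with $a_x\Omega=0$. Then
$a_x=\sum_{l\geq0}a_{x,l}$ with
$$a_{x,l}=a_{x,l}Q_{I(x,l)}\in\fB_{I(x,l)},\qquad
w_l:=\sup_x\|a_{x,l}\|=O(l^{-\infty}).$$
If also $a_x^*\Omega=0$, then $a_{x,l}=Q_{I(x,l)}a_{x,l}$. For $R\geq0$ and
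$\psi$ in the form domain of $N$,
\begin{equation}\label{eqn:b3}
\sum_x\Big\|\sum_{l\geq R}a_{x,l}\psi\Big\|^2
\leq\Big(\sum_{l\geq R}\sqrt{2l+1}\,w_l\Big)^2(\psi,N\psi).
\end{equation}
There are constants $C$ and $m_0$, independent of the family, such that
$\sum_l\sqrt{2l+1}\,w_l\leq C\sup_x\|\tau_{-x}(a_x)\|_{m_0}$.
\end{lmm}
{\it Proof:} Take $a_{x,0}=F_{\{x\}}(a_x)$ and
$a_{x,l}=F_{I(x,l)}(a_x)-F_{I(x,l-1)}(a_x)$ for $l\geq1$. All claims except
(\ref{eqn:b3}) follow from the properties of $F_I$ and from (\ref{eqn:b2}). The
bound (\ref{eqn:b3}) follows from the Minkowski inequality and
$\sum_xQ_{I(x,l)}\leq(2l+1)N$. {\it End of Proof.}
\bigskip

Let $a\in\fA_\infty$ satisfy $\varphi(a)=0$, and set $\xi=a\Omega$. As $\varphi$
is a product state for the $\fB_{\{x\}}$, we have
$|(\xi,U^x\xi)|\leq C\|a\|_{m_0}^2(1+|x|)^{-2}$, after increasing $m_0$ if
necessary. Thus $\|\xi(p)\|\leq C\|a\|_{m_0}$ almost everywhere. By the Parseval
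identity, for every $\psi\in\fH$,
\begin{equation}\label{eqn:b4}
\sum_x|(U^x\xi,\psi)|^2=\int|(\xi(p),\psi(p))|^2\frac{dp}{2\pi}
\leq C\|a\|_{m_0}^2\|\psi\|^2 .
\end{equation}

The main result of this section is the following.

\begin{pro}\label{pro:number}
There is a constant $C_0$ such that $(\psi,N\psi)\leq C_0(\psi,H\psi)$ for all
$\psi$ in the domain of $H$.
\end{pro}
We first write $H$ as a sum of terms which annihilate $\Omega$, by a well known
device (see \cite{Kitaev}, Appendix D). Take a real Schwartz function $g$ with
$\int g=1$ whose Fourier transform is supported in $(-\Delta,\Delta)$, and set
$$k=\int g(t)\,\alpha_t\big(h-\varphi(h)\big)\,dt,\qquad k_x=\tau_x(k).$$
Then $k=k^*\in\fA_\infty$ and $k\Omega=0$. Since $\delta$ commutes with
$\alpha_t$, we have $\delta(a)=\sum_x[k_x,a]$ on $\fA_\infty$. Thus
$H=\sum_xk_x$ on $\cal D$. Every translationally invariant state $\omega$
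satisfies $\omega(\delta(h))=0$, because the terms $x$ and $-x$ cancel. Applying
this to $\omega\circ\alpha_t$, we obtain
\begin{equation}\label{eqn:b5}
\omega(k)=\omega(h)-\varphi(h).
\end{equation}
We apply Lemma \ref{lmm:decomp} to $(k_x)$ and write $\Phi_I=k_{x,l}$ for
$I=I(x,l)$. On $\cal D$,
$$H=\sum_I\Phi_I,\qquad \Phi_I=\Phi_I^*=Q_I\Phi_IQ_I,\qquad
\|\Phi_I\|=O(|I|^{-\infty}).$$
For a finite interval $X$ we set $H_X=\sum_IF_X(\Phi_I)\in\fB_X$. Only the
intervals $I$ which meet $X$ contribute. The operator $H_X$ is the compression
of $H$ to the configurations supported in $X$. Therefore (A1) and the decay of
$\|\Phi_I\|$ give
\begin{equation}\label{eqn:b6}
H_X=Q_XH_XQ_X\geq\Delta Q_X,\qquad
\sup_X\Big\|H_X-\sum_{x\in X}k_x\Big\|<\infty .
\end{equation}
The next lemma is the only place where (A2) is used.

\begin{lmm}\label{lmm:unique}
For every $\theta>0$ there is $C_\theta$ such that
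$N_X\leq\theta|X|+C_\theta H_X$ for all intervals with $|X|\geq C_\theta$.
\end{lmm}
{\it Proof:} Otherwise there are intervals $X_j$ with $|X_j|\geq j$ and states
$\omega_j$ of $\fA$ such that
$\omega_j(N_{X_j})>\theta|X_j|+j\,\omega_j(H_{X_j})$. As $H_X\geq0$ and
$N_X\leq|X|$, this gives
$$\omega_j(N_{X_j})>\theta|X_j|,\qquad 0\leq\omega_j(H_{X_j})\leq|X_j|/j .$$
Along a subsequence, the states $|X_j|^{-1}\sum_{x\in X_j}\omega_j\circ\tau_x$
converge in the weak* topology to a translationally invariant state $\omega$.
By (\ref{eqn:b6}), $\omega(k)=0$. By (\ref{eqn:b5}), $\omega$ minimizes the
energy density, so $\omega=\varphi$.

The projections $\tau_{-x}(n_x)$ form a totally bounded set on which $\varphi$
vanishes. Choose a finite $\theta/2$-net in this set and let $e$ be the sum of
its elements. Then $n_x\leq\theta/2+\tau_x(e)$ for all $x$. Averaging over $X_j$
and taking the limit, we get $\theta\leq\theta/2+\varphi(e)=\theta/2$, a
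contradiction. {\it End of Proof.}
\bigskip

\noindent{\it Proof of Proposition \ref{pro:number}}
\\
Consider a partition of $\bfZ$ into intervals $X$ of length $L$. In
$\sum_XH_X-H$, the terms $\Phi_I$ with $I$ inside one block cancel. For the
other terms we have
$$F_X(\Phi_I)\leq\|\Phi_I\|N_{I\cap X},\qquad -\Phi_I\leq\|\Phi_I\|N_I ,$$
so each contributes at most $2\|\Phi_I\|N_I$. A given $I$ is cut by at most
$|I|$ of the $L$ possible partitions. Averaging over the partitions, we obtain
the following inequality of forms on $\cal D$:
\begin{equation}\label{eqn:b7}
\frac1L\sum_{|X|=L}H_X\leq H+\frac MLN,\qquad
M=2\sup_y\sum_{I\ni y}|I|\,\|\Phi_I\|<\infty .
\end{equation}
Now let $L\geq C_\theta$. We compress the inequality of Lemma \ref{lmm:unique}
by $Q_X$ and use (\ref{eqn:b6}):
$$N_X\leq\theta L\,Q_X+C_\theta H_X\leq(\theta L/\Delta+C_\theta)H_X .$$
Summing over $X$ and using (\ref{eqn:b7}),
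$$N\leq\Big(\frac{\theta L}{\Delta}+C_\theta\Big)H
+\Big(\frac{\theta M}{\Delta}+\frac{C_\theta M}{L}\Big)N .$$
We choose first $\theta$ and then $L$ so that the last coefficient is at most
$1/2$. This proves the claim on $\cal D$. It extends to the domain of $H$
because $\cal D$ is a core and the form of $N$ is lower semicontinuous.
\\
{\it End of Proof of Proposition \ref{pro:number}}

\section{Detection Lemma}\label{Detection}
If $B$ is almost local and raises the energy, then $BB^*$ is a particle counter
in the sense of H.Araki and R.Haag \cite{ArakiHaag}. We show that finitely many
counters, with their translates, detect every excited state of bounded energy.
The essential point is that their transfers can be taken arbitrarily close to
$\Sigma_1$. We write $\fH^E=\cE((0,E]\times\bfT)\fH$.

\begin{pro}\label{pro:detect}
Let $E\geq\Delta$ and $0<\eta<\Delta$. There are points
$q_1,\dots,q_s\in\Sigma_1$ and almost local operators $B_1,\dots,B_s$ such that
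the transfer of $B_i$ lies in the ball of radius $\eta$ around $q_i$, and
\begin{equation}\label{eqn:c1}
\|\psi\|^2\leq\sum_{i=1}^s\sum_{x\in\bfZ}\|\tau_x(B_i)^*\psi\|^2
\qquad(\psi\in\fH^E).
\end{equation}
\end{pro}
In this section we call an almost local operator {\it $\eta$-sharp} if its
transfer lies in a ball of radius $\eta$ around a point of $\Sigma_1$. The next
lemma says that a cluster surrounded by enough vacuum can be removed by such
operators, whatever the state is further away.

\begin{lmm}\label{lmm:collar}
Let $(b_x)$ be a uniform family with $b_x^*\Omega=0$, and let $\theta>0$. There
are $R_0$ and finitely many $\eta$-sharp operators $B_i$ such that, for
$R\geq R_0$ and $\psi\in\fH^E$,
$$\sum_x\|\Pi_{I(x,R)}b_x^*\psi\|^2
\leq\theta\|\psi\|^2+\sum_{i,x}\|\tau_x(B_i)^*\psi\|^2 .$$
\end{lmm}
{\it Proof:} The set $\{\tau_{-x}(b_x)\}$ is totally bounded in
$\|\cdot\|_{m_0}$. We choose a finite net inside it. We then replace each element
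$a$ of the net by $a_f$, where $f(\lambda,p)=f_0(\lambda/\Lambda)$,
$f_0\in C_c^\infty(\bfR)$ and $f_0(0)=1$. This preserves $a^*\Omega=0$, and
$a_f\to a$ in $\fA_\infty$ as $\Lambda\to\infty$. We obtain finitely many
$a^j\in\fA_\infty$ with compact transfer and $(a^j)^*\Omega=0$ such that
$$b_x=\tau_x(a^{j(x)})+r_x ,$$
where $\sup_x\|\tau_{-x}(r_x)\|_{m_0}$ is as small as we wish. Since
$r_x^*\Omega=0$, Lemma \ref{lmm:decomp} and Proposition \ref{pro:number} allow
us to arrange
\begin{equation}\label{eqn:c2}
2\sum_x\|r_x^*\psi\|^2\leq\frac\theta2\|\psi\|^2\qquad(\psi\in\fH^E).
\end{equation}
The vector $a^j\Omega$ is orthogonal to $\Omega$, so its spectral support is a
compact subset of $\Sigma_1$. Choose finitely many $f_{ji}\in C_c^\infty$, each
supported in a ball of radius $\eta$ around a point of $\Sigma_1$, with
$\sum_if_{ji}=1$ on this compact set. We set
$$B_{ji}=(a^j)_{f_{ji}},\qquad D_j=a^j-\sum_iB_{ji}.$$
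The operators $B_{ji}$ are $\eta$-sharp, and $D_j\Omega=D_j^*\Omega=0$. With a
constant $C$ independent of $R$ and $x$,
$$\|\Pi_{I(x,R)}b_x^*\psi\|^2\leq2\|r_x^*\psi\|^2
+4\sum_j\|\Pi_{I(x,R)}\tau_x(D_j)^*\psi\|^2
+C\sum_{j,i}\|\tau_x(B_{ji})^*\psi\|^2 .$$
We decompose $\tau_x(D_j)^*$ by Lemma \ref{lmm:decomp}. The terms with $l\leq R$
have $Q_{I(x,l)}$ on the left, so $\Pi_{I(x,R)}$ annihilates them. By
(\ref{eqn:b3}) and Proposition \ref{pro:number}, the sum over $x$ of the middle
term is at most $\frac\theta2\|\psi\|^2$ for all large $R$. Together with
(\ref{eqn:c2}) this proves the lemma, after absorbing $C$ into $B_{ji}$.
{\it End of Proof.}
\bigskip

\noindent{\it Proof of Proposition \ref{pro:detect}}
\\
Fix an integer $n\geq2C_0E$. By Proposition \ref{pro:number}, the non-zero
configurations with at most $n$ occupied sites carry at least half of
$\|\psi\|^2$ for every $\psi\in\fH^E$.

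Let $0=L_0<L_1<\dots<L_n$ be integers. Let ${\cal Y}_j(x)$ be the set of
configurations supported in $[x,x+L_j]$ in which $x$ is occupied. Consider a
non-zero configuration with at most $n$ occupied sites, and let $x$ be the
leftmost one. At least one of the $n$ intervals $(x+L_j,x+L_{j+1}]$ is
unoccupied. For this $j$, the restriction of the configuration to
$I(x,L_{j+1})$ belongs to ${\cal Y}_j(x)$. For $Y$ supported in $I$, the
operator $b_Y\Pi_Ib_Y^*$ projects onto the configurations which agree with $Y$
on $I$. Therefore
\begin{equation}\label{eqn:c3}
\frac12\|\psi\|^2\leq\sum_{j=0}^{n-1}\sum_x\sum_{Y\in{\cal Y}_j(x)}
\|\Pi_{I(x,L_{j+1})}b_Y^*\psi\|^2 .
\end{equation}
We choose the $L_j$ recursively. Once $L_j$ is fixed, the operators $b_Y$ with
$Y\in{\cal Y}_j(x)$ form at most $d^{L_j+1}$ uniform families indexed by $x$. We
apply Lemma \ref{lmm:collar} to each of them with
$\theta=(4n\,d^{L_j+1})^{-1}$. Then we take $L_{j+1}>L_j$ larger than all the
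resulting $R_0$. The error terms in (\ref{eqn:c3}) add up to at most
$\frac14\|\psi\|^2$. After multiplying all the $\eta$-sharp operators by $2$, we
obtain (\ref{eqn:c1}).
\\
{\it End of Proof of Proposition \ref{pro:detect}}

\section{Mass Shells}\label{Shells}
Let $(\lambda_0,p_0)\in\Sigma_1\setminus\Sigma_2$. We choose a compact rectangle
$V\times K_0\subset(0,\infty)\times\bfT$ which contains this point in its
interior and is disjoint from $\Sigma_2$.

\begin{lmm}\label{lmm:frame}
There are $a_1,\dots,a_s\in\fA_{loc}$ with $\varphi(a_i)=0$ such that the
vectors $\xi_i=a_i\Omega$ have the following property. For almost every
$p\in K_0$ and every $v$ in the spectral subspace of $H(p)$ for $V$,
\begin{equation}\label{eqn:d1}
\|v\|^2\leq\sum_{i=1}^s|(\xi_i(p),v)|^2 .
\end{equation}
In particular this subspace has dimension at most $s$.
\end{lmm}
{\it Proof:} Apply Proposition \ref{pro:detect} with $E=\max V$ and
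$\eta<\dist(V\times K_0,\Sigma_2)$. Let $\psi\in\cE(V\times K_0)\fH$. Suppose
that $q\in\Sigma_1$ is in the spectral support of $\tau_x(B_i)^*\psi$. By
(\ref{eqn:b1}), the point $q+q_i\in\Sigma_2$ is then within $\eta$ of
$V\times K_0$, which is impossible. Hence $\tau_x(B_i)^*\psi$ is a multiple of
$\Omega$, and (\ref{eqn:c1}) reads
$$\|\psi\|^2\leq\sum_{i,x}|(U^xB_i\Omega,\psi)|^2 .$$
By (\ref{eqn:b4}), the same inequality holds with $B_i$ replaced by a strictly
local $a_i$ which has $\varphi(a_i)=0$ and is sufficiently close to $2B_i$ in
$\|\cdot\|_{m_0}$. By the identity in (\ref{eqn:b4}), this is an inequality
between decomposable operators. It therefore holds in almost every fibre.
{\it End of Proof.}
\bigskip

Let $\nu_p$ be the sum over $i$ of the spectral measures of $H(p)$ in the
vectors $\xi_i(p)$. For almost every $p\in K_0$, the restriction of $\nu_p$ to
$V$ consists of at most $s$ atoms. They are exactly the eigenvalues of $H(p)$ in
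$V$, and each has mass at least $1$ by (\ref{eqn:d1}). For
$f\in C_c^\infty(\bfR)$,
\begin{equation}\label{eqn:d2}
\nu_p(f)=\sum_{i,x}e^{ipx}(\xi_i,f(H)U^x\xi_i)\qquad\mbox{almost everywhere.}
\end{equation}
The right-hand side is continuous in $p$, because $(a_i)_f$ is almost local.

\begin{lmm}\label{lmm:section}
There are at most $s$ points $\lambda$ in the interior of $V$ with
$(\lambda,p_0)\in\Sigma$.
\end{lmm}
{\it Proof:} Suppose that there are $s+1$ such points $\lambda_j$. Take smooth
functions $f_j\geq0$ with disjoint supports in $V$ such that $f_j=1$ near
$\lambda_j$. Every neighbourhood of $p_0$ contains a set of positive measure on
which $\nu_p(f_j)\geq1$. By the continuity in (\ref{eqn:d2}), all $\nu_p(f_j)$
are positive for almost every $p$ near $p_0$. Then $\nu_p$ has $s+1$ atoms in
$V$, a contradiction. {\it End of Proof.}
\bigskip

By Lemma \ref{lmm:section} we can choose $\lambda_-<\lambda_0<\lambda_+$ in $V$
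and a closed arc $K_1\subset K_0$ around $p_0$ such that $\Sigma$ is disjoint
from a neighbourhood of $\{\lambda_-,\lambda_+\}\times K_1$. We set
$$M_n(p)=\int_{(\lambda_-,\lambda_+)}\lambda^n\,\nu_p(d\lambda),
\qquad n=0,1,2,\dots$$
The next proof uses an interpolation argument familiar from the theory of
separately analytic functions.

\begin{lmm}\label{lmm:moment}
In the interior of $K_1$, each $M_n$ agrees almost everywhere with a real
analytic function.
\end{lmm}
{\it Proof:} Let $a,b\in\fA_{loc}$ with $\varphi(a)=0$. By the Lieb--Robinson
bound, $\alpha_t\tau_x(b)$ is within $Ce^{C|t|-\kappa|x|}$ of an operator
supported at distance at most $|x|/2$ from $x$. Together with exponential
clustering (\cite{HastingsKoma}, \cite{NachtergaeleSims}) this gives, for some
$\kappa>0$,
\begin{equation}\label{eqn:d3}
|\varphi(a^*\alpha_t\tau_x(b))|\leq Ce^{C|t|-\kappa|x|}.
\end{equation}
For $j=1,2,\dots$ let $f_j$ be the convolution of the indicator function of
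$(\lambda_-,\lambda_+)$ with the Gaussian density of variance $1/j$. Its Fourier
transform is bounded by $Ce^{-t^2/2j}$. We set
$$G_j(p)=\sum_{i,x}e^{ipx}\big(\xi_i,f_j(H)U^x\delta^n(a_i)\Omega\big).$$
The operator $\delta^n(a_i)$ is strictly local. By (\ref{eqn:d3}), $G_j$ is
holomorphic in the strip $|{\rm Im}\,p|<\kappa/2$ and satisfies
$|G_j|\leq Ce^{Cj}$ there.

For almost every real $p$ we have
$G_j(p)=\int f_j(\lambda)\lambda^n\nu_p(d\lambda)$. The integral
$\int\lambda^n\nu_p(d\lambda)$ is essentially bounded, by the estimate preceding
(\ref{eqn:b4}). For almost every $p\in K_1$, the support of $\nu_p$ stays a
fixed distance away from $\lambda_\pm$. Thus $|G_j-M_n|\leq Ce^{-cj}$ almost
everywhere on $K_1$, with $c>0$. By continuity, $|G_{j+1}-G_j|\leq Ce^{-cj}$
everywhere on $K_1$.

Let $w$ be the harmonic measure of $K_1$ in the strip slit along $K_1$. The
two-constants theorem gives
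$$|G_{j+1}(p)-G_j(p)|\leq C\exp\big\{-cj\,w(p)+Cj\,(1-w(p))\big\}.$$
As $w$ tends to $1$ at each interior point of $K_1$, the sequence $G_j$
converges uniformly in a complex neighbourhood of that point.
{\it End of Proof.}
\bigskip

\noindent{\it Proof of Theorem \ref{th:shell}}
\\
(i) The bound on the rank is in Lemma \ref{lmm:frame}. Consider the Hankel
determinant $\det(M_{i+j}(p))_{0\leq i,j<r}$. It is non-zero exactly when
$\nu_p$ has at least $r$ atoms in $(\lambda_-,\lambda_+)$. Let $r\leq s$ be the
largest order for which this analytic function does not vanish identically.
Then there are exactly $r$ atoms for almost every $p\in K_1$.

The coefficients of the monic polynomial of degree $r$ which vanishes at these
atoms solve a linear system with the above Hankel matrix. They are thus
meromorphic in $p$. They are essentially bounded, so they are analytic. By
continuity the polynomial has only real roots for every $p$ in the interior of
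$K_1$. We now use a theorem of F.Rellich (see \cite{AKLM}): if a monic
polynomial depends analytically on one real parameter and has only real roots,
then its roots can be labelled as real analytic functions of the parameter. In
$(\lambda_-,\lambda_+)\times{\rm int}\,K_1$, the support $\Sigma$ of $\cE$ is
the union of their graphs.

(ii) A point of $\Sigma_1$ with energy $\Delta$ is not in $\Sigma_2$. A point of
$\Sigma_2$ with energy $\lambda$ is the sum of two points of $\Sigma_1$ with
energies at most $\lambda-\Delta$. By induction, every point of $\Sigma_1$ is a
finite sum of points of $\Sigma_1\setminus\Sigma_2$.

The converse is the usual additivity of the spectrum. Given $q,q'\in\Sigma_1$,
take almost local $B,B'$ with transfers in small balls around $q,q'$ and with
$B\Omega\neq0$, $B'\Omega\neq0$. By clustering,
$\|B\tau_x(B')\Omega\|\to\|B\Omega\|\,\|B'\Omega\|$ as $x\to\infty$. By
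(\ref{eqn:b1}), $\Sigma$ meets every neighbourhood of $q+q'$.
\\
{\it End of Proof of Theorem \ref{th:shell}}

\section{Two-Particle Scattering}\label{Scattering}
We follow the time dependent method of V.Enss \cite{Enss}. The two-particle wave
function $J^*e^{-itH}\psi$ and its equation of motion were studied by W.Dybalski
and C.G\'erard \cite{DybalskiGerard}, and in \cite{Dybalski} for spin systems.
The new input is Proposition \ref{pro:detect}, which shows that no state escapes
these wave functions.

Let $B_1,B_2$ be an admissible pair. The operator $J$ of (\ref{eqn:a1}) is
bounded. Indeed, the vectors $\tau_x(B_1)\tau_y(B_2)\Omega$ lie in one space
$\fH^E$. For $\psi\in\fH^E$, (\ref{eqn:b4}), Lemma \ref{lmm:decomp} and
Proposition \ref{pro:number} give
$$\sum_{x,y}|(U^yB_2\Omega,\tau_x(B_1)^*\psi)|^2
\leq C\sum_x\|\tau_x(B_1)^*\psi\|^2\leq C'\|\psi\|^2 .$$
We assume that $\epsilon_2'(p_2)-\epsilon_1'(p_1)\geq2v>0$ on $K_1\times K_2$.
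For $S\subset\bfR$, let $\chi_S$ be the projection of $l^2(\bfZ^2)$ onto the
functions supported in $\{y-x\in S\}$. If the velocities are ordered the other
way, we replace $y-x$ by $x-y$ throughout.

\begin{lmm}\label{lmm:cook}
The limits $W^\pm$ exist. Every vector in their range has a joint spectral
measure which is absolutely continuous with respect to Lebesgue measure. As
$R\to\infty$,
\begin{gather}
\|(W^+-J)\chi_{[R,\infty)}\|=O(R^{-\infty}),\label{eqn:e1}\\
\sup_{t\geq0}\|(e^{-itH}Je^{itH_0}-J)\chi_{(-\infty,-R]}\|=O(R^{-\infty}).
\label{eqn:e2}
\end{gather}
Moreover $\chi_{(-\infty,0]}e^{-itH_0}J^*\to0$ strongly as $t\to+\infty$.
\end{lmm}
{\it Proof:} Write $\epsilon_1(p)=\sum_z\check\epsilon_1(z)e^{-ipz}$ and set
$$D=\delta(B_1)-\sum_z\check\epsilon_1(z)\tau_z(B_1)\in\fA_\infty .$$
Since $HB_j\Omega=\epsilon_j(P)B_j\Omega$ and $B_j^*\Omega=0$, we have
$D\Omega=D^*\Omega=0$. The operator $T=HJ-JH_0$ maps the basis vector at $(x,y)$
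to
$$\tau_x(D)\tau_y(B_2)\Omega=U^x[D,\tau_{y-x}(B_2)]\Omega .$$
The commutator $[D,\tau_n(B_2)]$ has zero expectation in $\varphi$, and its norm
$\|\cdot\|_{m_0}$ is $O(|n|^{-\infty})$. By (\ref{eqn:b4}),
\begin{equation}\label{eqn:e3}
\|T\chi_{\{n\}}\|=O(|n|^{-\infty}).
\end{equation}
Take $\zeta_j\in C^\infty(\bfT)$ supported in $K_j$ and equal to $1$ near the
momenta which occur in the transfer of $B_j$. With
$Z=\zeta_1(P_1)\zeta_2(P_2)$ and $\zeta_j$ real, we have $J=JZ$, $J^*=ZJ^*$ and
$T=TZ$. The operator $e^{-itH_0}Z$ is the convolution with
$u_1(t,z_1)u_2(t,z_2)$, where
$$u_j(t,z)=\int e^{ipz-it\epsilon_j(p)}\zeta_j(p)\frac{dp}{2\pi}.$$
Let $\rho_j=\dist(z_j,t\epsilon_j'(K_j))$. Integration by parts gives
$u_j(t,z_j)=O(\rho_j^{-\infty})$ for $\rho_j\geq v|t|/4$. In particular
$\|u_j(t,\cdot)\|_{l^1}\leq C(1+|t|)$. If $t,R\geq0$ and $z_2-z_1\leq vt-R/2$,
then $\rho_1+\rho_2\geq vt+R/2$. Hence the restriction of the kernel to this set
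has $l^1$ norm $O((R+t)^{-\infty})$, and
$$\|\chi_{(-\infty,R/2+vt]}\,e^{-itH_0}Z\chi_{[R,\infty)}\|=O((R+t)^{-\infty}).$$
We combine this with (\ref{eqn:e3}), and argue symmetrically for negative times.
For $t,R\geq0$ we obtain
\begin{equation}\label{eqn:e4}
\|Te^{-itH_0}\chi_{[R,\infty)}\|+\|Te^{itH_0}\chi_{(-\infty,-R]}\|
=O((R+t)^{-\infty}).
\end{equation}
For finitely supported $g$, the same kernel estimate gives
$$\|\chi_{(-\infty,vt/2]}e^{-itH_0}Zg\|+\|\chi_{[-vt/2,\infty)}e^{itH_0}Zg\|
=O(t^{-\infty}).$$
By density this proves the last claim of the lemma. It also shows that
$\|Te^{-itH_0}g\|$ is integrable over $\bfR$. The derivative of
$e^{itH}Je^{-itH_0}$ is $ie^{itH}Te^{-itH_0}$, and $J$ is bounded. Thus $W^\pm$
exist, and integration of (\ref{eqn:e4}) gives (\ref{eqn:e1}) and
(\ref{eqn:e2}).

Finally, $W^\pm=W^\pm Z$ intertwines $(H_0,P_1+P_2)$ with $(H,P)$. The map
$(p_1,p_2)\mapsto(\epsilon_1(p_1)+\epsilon_2(p_2),p_1+p_2)$ has non-zero
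Jacobian on $K_1\times K_2$. This gives the absolute continuity.
{\it End of Proof.}
\bigskip

In particular $\fH_2^\pm\subset\fH_c$, and both spaces are invariant under
$\cE(\cdot)$. We write $\psi_t=e^{-itH}\psi$. For a function $F\geq0$ of $t$ we
set $\langle F\rangle=\limsup_{T\to\infty}T^{-1}\int_0^TF(t)dt$.

\begin{lmm}\label{lmm:decay}
Let $\psi\in\fH_c$.
\\
(i) If $a\in\fA_\infty$ and $\varphi(a)=0$, then
$\big\langle\sum_x|(U^xa\Omega,\psi_t)|^2\big\rangle=0$.
\\
(ii) If $\psi\perp\fH_2^+$, then $\langle\|J^*\psi_t\|^2\rangle=0$ for every
admissible pair.
\end{lmm}
{\it Proof:} (i) Set $\xi=a\Omega$. By (\ref{eqn:b4}) the sum equals
$\int|(\xi(p),e^{-itH(p)}\psi(p))|^2dp/2\pi$. For almost every $p$, the time
average of the integrand tends to zero by Wiener's theorem. The integrand is
dominated by $C\|\psi(p)\|^2$.

(ii) We divide $J^*\psi_t$ into three parts. Since $(W^+)^*\psi_t=0$,
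(\ref{eqn:e1}) gives
$$\|\chi_{[R,\infty)}J^*\psi_t\|=O(R^{-\infty})$$
uniformly in $t$. By (\ref{eqn:e2}), for $t\geq0$,
$$\|\chi_{(-\infty,-R]}J^*\psi_t\|
\leq\|\chi_{(-\infty,-R]}e^{-itH_0}J^*\psi\|+O(R^{-\infty}),$$
and the first term on the right tends to zero as $t\to\infty$. The remaining
part $\|\chi_{(-R,R)}J^*\psi_t\|^2$ is a finite sum of expressions as in (i),
with $a=B_1\tau_n(B_2)$ and $|n|<R$. Thus
$\langle\|J^*\psi_t\|^2\rangle=O(R^{-\infty})$ for every $R$.
{\it End of Proof.}
\bigskip

It remains to remove the thresholds. We call a point of
$\Sigma_1\setminus\Sigma_2$ {\it regular} if $\Sigma$ is a single analytic graph
near it. The slope of this graph is the {\it velocity} of the point. A pair
$(q_1,q_2)$ is {\it good} if both points are regular and their velocities
differ. Good pairs form an open subset of $\Sigma_1\times\Sigma_1$. We set
$$\cT=O\cap\{q_1+q_2:\ (q_1,q_2)\in\Sigma_1\times\Sigma_1
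\mbox{ is not good}\}.$$

\begin{lmm}\label{lmm:threshold}
$\cT$ is a Borel set, and $\cE(\cT)\fH_c=\{0\}$.
\end{lmm}
{\it Proof:} The pairs which are not good form a closed set, and addition is a
proper map on $\Sigma_1\times\Sigma_1$. Hence $\cT$ is relatively closed in $O$.

If $q_1+q_2\in O$ with $q_1,q_2\in\Sigma_1$, then neither $q_1$ nor $q_2$ is in
$\Sigma_2$. By Theorem \ref{th:shell}, $\Sigma_1\setminus\Sigma_2$ is a
countable union of analytic graphs over compact arcs. It has only countably many
non-regular points, because distinct analytic graphs meet at isolated points.

Fix the total momentum $p$. The pairs containing a non-regular point give
countably many energies. A pair of regular points with equal velocities gives a
critical value of one of countably many functions
$p_1\mapsto\epsilon_1(p_1)+\epsilon_2(p-p_1)$. An analytic function has only
finitely many critical values on a compact arc. Thus
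$\{\lambda:(\lambda,p)\in\cT\}$ is countable for every $p$. For $\psi\in\fH_c$,
the spectral measure of $\psi(p)$ has no atoms for almost every $p$, so
$\cE(\cT)\psi=0$. {\it End of Proof.}
\bigskip

\noindent{\it Proof of Theorem \ref{th:complete}}
\\
We treat the sign $+$. The other sign is obtained by reversing the direction of
time. By Lemma \ref{lmm:cook}, both assertions follow once we show
$\cE(O)\fH_c\subset\fH_2^+$.

Suppose that this fails. By Lemma \ref{lmm:threshold}, some vector of
$\fH_c\ominus\fH_2^+$ has a point $q_0=(\lambda_0,p_0)\in O\setminus\cT$ in its
spectral support. We choose $0<\eta<\Delta$ with the following two properties.
\begin{description}
\item[(a)] $3\eta<\dist(q_0,\Sigma_3)$.
\item[(b)] If $q,q'\in\Sigma_1$ and $|q+q'-q_0|\leq3\eta$, then any two almost
local operators with transfers in the balls of radius $\eta$ around $q$ and $q'$
form an admissible pair.
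\end{description}
Property (b) holds for all small $\eta$ by compactness, since every pair in
$\Sigma_1\times\Sigma_1$ with sum $q_0$ is good. Let
$\psi\in\fH_c\ominus\fH_2^+$ be a non-zero vector with spectral support in the
ball of radius $\eta$ around $q_0$. We take $B_i$ and $q_i$ from Proposition
\ref{pro:detect}, with this $\eta$ and $E=\lambda_0+\eta$.

We apply (\ref{eqn:c1}) to $\psi_t$. We then apply it again to the component of
each $\tau_x(B_i)^*\psi_t$ orthogonal to $\Omega$, which also lies in $\fH^E$.
As $B_j^*\Omega=0$, the result is
$$\|\psi\|^2\leq\sum_{i,x}|(U^xB_i\Omega,\psi_t)|^2
+\sum_{i,j}\sum_{x,y}\|\tau_y(B_j)^*\tau_x(B_i)^*\psi_t\|^2 .$$
The vector $\tau_y(B_j)^*\tau_x(B_i)^*\psi_t$ has spectral support within
$3\eta$ of $q_0-q_i-q_j$. By (a), this support does not meet $\Sigma_1$. So the
vector is a multiple of $\Omega$, and it vanishes unless
$|q_i+q_j-q_0|\leq3\eta$. In that case $B_i,B_j$ is an admissible pair by (b).
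Writing $J_{ij}$ for its operator $J$, we have
$$\|\psi\|^2\leq\sum_{i,x}|(U^xB_i\Omega,\psi_t)|^2
+\sum_{(i,j)\ {\rm admissible}}\|J_{ij}^*\psi_t\|^2$$
for all $t$. By Lemma \ref{lmm:decay}, the time average of the right-hand side
is zero. This contradicts $\psi\neq0$.
\\
{\it End of Proof of Theorem \ref{th:complete}}

\section{Three Particles}\label{Example}
The example is a clock Hamiltonian in the sense of R.Feynman \cite{Feynman}. It
has a head which moves back and forth, as in the construction of D.Gottesman and
S.Irani \cite{GottesmanIrani}. Here the head runs between two walls and pushes
one of them outwards. The three particles are not bound, but they never separate
at a positive speed.
\bigskip

\noindent{\it Proof of Theorem \ref{th:example}}
\\
The one-site space has an orthonormal basis $\circ$ (empty), $w$ (wall),
$\triangleright$ and $\triangleleft$ (heads). Let $N$ be the number of non-empty
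sites. We consider the following four moves on adjacent sites:
$$({\triangleright}\,{\circ})\to({\circ}\,{\triangleright}),\qquad
({\circ}\,{\triangleleft})\to({\triangleleft}\,{\circ}),\qquad
({\triangleright}\,w\,{\circ})\to({\circ}\,{\triangleleft}\,w),\qquad
(w\,{\triangleleft})\to(w\,{\triangleright}).$$
Let $A$ be the sum, over all positions, of the matrix units which perform these
moves and of their adjoints. The Hamiltonian is
$$H=\mu N+A,\qquad\mu>2 .$$
The operator $A$ conserves $N$. In any configuration, each head takes part in at
most one forward move and at most one backward move. Hence $\pm A\leq2N$ and
$H\geq(\mu-2)N$, in every finite interval as well. The empty state is therefore
the only translationally invariant state of minimal energy density. A single
head has energy $\mu+2\cos p$. Thus (A1) and (A2) hold, with $\Delta=\mu-2$.

Let $\mathfrak K$ be the closed span of the configurations with exactly three
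non-empty sites, which read wall, head, wall from left to right. This space is
invariant under $H$ and $U$, and the position of the left wall is conserved.
Each of these configurations has exactly one successor. Each has exactly one
predecessor, except for $(w\,{\triangleleft}\,w)$, which has none.

Suppose that there are $m$ sites between the walls. The head runs from the right
wall to the left wall and back through $2m$ configurations, and then $m$
increases by one. For a fixed left wall, the configurations therefore form a
single half-line $j=0,1,2,\dots$, and $m(m-1)\leq j<m(m+1)$. We conclude that
$${\mathfrak K}=l^2(\bfZ)\otimes l^2(\{0,1,2,\dots\}),\qquad
H=3\mu+1\otimes A_0 .$$
Here $U$ is the shift of the first factor, and $A_0$ is the adjacency matrix of
the half-line. The spectrum of $A_0$ is $[-2,2]$ and is purely absolutely
continuous. Hence ${\mathfrak K}\subset\fH_c$. The energy on $\mathfrak K$ is at
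most $3\mu+2=3\Delta+8$, which is less than $(3+\theta)\Delta$ for large $\mu$.

Let $\psi\in\mathfrak K$ be a configuration with index $j_0$. The norm of the
part of $\psi_t$ with $j>j_0+6|t|$ is at most $\sum_{n>6|t|}(2|t|)^n/n!$, which
tends to zero. The configuration with index $j$ has diameter
$m+1\leq\sqrt j+2$. Up to a vector whose norm tends to zero, $\psi_t$ is thus a
superposition of configurations of diameter at most $C\sqrt{|t|}$.

Now let $\Psi$ be a multi-particle state as in Definition \ref{df:multi}. We
replace each $B_j$ by its conditional expectation, with respect to the empty
state, onto $[-c|t|/4,c|t|/4]$. The total error is $O(|t|^{-\infty})$. The
truncated operators $\tau_{x_j}(B_j)$ have disjoint supports and zero vacuum
expectation, so each of them creates a non-empty site in its support. Up to a
vector whose norm tends to zero, $e^{-itH}\Psi$ is thus a superposition of
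configurations of diameter at least $c|t|/2$. It follows that
$(\psi,\Psi)=(\psi_t,e^{-itH}\Psi)\to0$. Hence $\mathfrak K$ is orthogonal to
$\Psi$.
\\
{\it End of Proof of Theorem \ref{th:example}}

\begin{rmk}
An isolated wall does not move, so one mass shell of this model is flat. We have
not decided whether there is an example without flat shells. Nor have we decided
whether completeness holds inside $\Sigma_3$ for particular models such as the
AKLT chain. Theorem \ref{th:example} shows that a proof of the latter must use
more than (A1) and (A2).
\end{rmk}

\end{document}
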